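\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Everywhere discontinuous polyharmonic maps]{Everywhere discontinuous biharmonic and polyharmonic maps into spheres in supercritical dimensions}
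\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The regularity and blow-up theory of biharmonic maps in dimensions $n\ge5$ rests on stationarity. For harmonic maps, Rivi\`ere [Acta Math. 1995] showed that without stationarity there need not be a single point of continuity. We prove the same for biharmonic maps and for polyharmonic maps of every order. For all $k\ge2$, $n>2k$ and $m\ge2$, there are weakly $k$-polyharmonic maps from $B^n$ to $\Sp^m$, of arbitrarily small energy, which are discontinuous at every point. In dimension $2k+1$, every smooth nonconstant $\Sp^2$-valued boundary datum has infinitely many such extensions.
\end{abstract}

\maketitle

\section{Introduction and main results}

A basic question about harmonic type maps in supercritical dimensions is how much regularity follows from the Euler--Lagrange equation alone. For harmonic maps it was answered in 1995 by Rivi\`ere \cite{Riviere}, who constructed weakly harmonic maps from $B^3$ to $\Sp^2$ that are discontinuous everywhere. For biharmonic maps the question has, to our knowledge, been open since their regularity theory was started by Chang--Wang--Yang \cite{CWY}. The purpose of this paper is to settle it for sphere-valued maps, and at the same time for polyharmonic maps of all orders.

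We begin with the definitions. For $k\ge2$ and a bounded smooth domain $\Om\subset\R^n$, consider the energy
\[
E(u,\Om)=\int_\Om|\na^ku|^2\,dx,\qquad u\in H^k(\Om,\Sp^m),
\]
where $H^k(\Om,\Sp^m)$ consists of the maps in $H^k(\Om,\R^{m+1})$ with $|u|=1$ a.e. When $k=2$, this differs from $\int_\Om|\Delta u|^2$ by a null Lagrangian, so the two energies have the same critical points. The dimension $n=2k$ is critical, and the dimensions $n>2k$ are supercritical.

\begin{definition}[Weakly polyharmonic maps]
A map $u\in H^k(\Om,\Sp^m)$ is weakly $k$-polyharmonic, or weakly biharmonic if $k=2$, if
\begin{equation}\label{eq:weak}
\int_\Om\na^ku\cdot\na^k\big(\varphi-(\varphi\cdot u)u\big)\,dx=0\qquad\text{for all }\varphi\in C_0^\infty(\Om,\R^{m+1}).
\end{equation}
It is stationary if it is also critical for variations of the domain.
\end{definition}

In the critical dimension, \eqref{eq:weak} is enough for smoothness. This is due to Chang--Wang--Yang \cite{CWY} for $k=2$, see also Strzelecki \cite{Strzelecki}. For general $k$ it is due to Gastel--Scheven \cite{GS} and Goldstein--Strzelecki--Zatorska-Goldstein \cite{GSZ}.

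In dimensions $n\ge5$, stationary biharmonic maps are smooth outside a closed $\HH^{n-4}$-null set, by \cite{CWY} for spheres and by Wang \cite{Wang} for general targets; see also Struwe \cite{Struwe}. Scheven \cite{Scheven} extended the defect measure theory of Lin \cite{Lin} to these maps. Very recently, Guo--Wang--Xiang \cite{GWX} proved the energy identity for stationary biharmonic maps into spheres. Its counterparts for harmonic maps are the theorems of Lin--Rivi\`ere \cite{LR} and Naber--Valtorta \cite{NV}. All of this biharmonic theory starts from a small energy regularity theorem, in which stationarity enters through the monotonicity formula.

Much less is known about general weak solutions. Hong--Wang \cite{HW} and Hong--Yin \cite{HY} produced weakly biharmonic maps from five-dimensional domains to $\Sp^4$ by minimizing relaxed energies, in the spirit of Bethuel--Brezis--Coron \cite{BBC}, and proved partial regularity for them. We are not aware of any earlier weakly biharmonic map whose singular set has positive $\HH^{n-4}$-measure. Our main result shows that the singular set can be the whole domain. Below, $\osc$ denotes the essential oscillation.

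\begin{theorem}\label{thm:main}
Let $k\ge2$ and let $\Om\subset\R^{2k+1}$ be a bounded smooth domain. Suppose that $u_0\in C^\infty(\overline\Om,\Sp^2)$ is not constant on $\pa\Om$, and let $\ep>0$. Then there are infinitely many weakly $k$-polyharmonic maps $w\in H^k(\Om,\Sp^2)$ with $w-u_0\in H^k_0(\Om)$ such that:
\begin{itemize}
\item[(i)] $\osc_Bw\ge\eta_0$ for every ball $B\subset\Om$, where $\eta_0>0$ depends only on $k$;
\item[(ii)] $E(w,\Om)\le E(u_0,\Om)+\ep$;
\item[(iii)] $w$ minimizes the energy under smooth rotations of its values:
\begin{equation}\label{eq:rot}
E(\exp(\xi)w,\Om)\ge E(w,\Om)\qquad\text{for all }\xi\in C_0^\infty(\Om,\so(3)).
\end{equation}
\end{itemize}
\end{theorem}

By (i), no representative of $w$ is continuous at any point. By (iii), stability under variations of the target cannot replace stationarity in the regularity theory. Passing to higher dimensions and to larger spheres, we obtain a complete answer for biharmonic maps into spheres.

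\begin{corollary}\label{cor:main}
For $k\ge2$, $n>2k$ and $m\ge2$, there are everywhere discontinuous weakly $k$-polyharmonic maps $B_1^n\to\Sp^m$ of arbitrarily small energy. Everywhere discontinuous weakly biharmonic maps $B^n_1\to\Sp^m$ exist if and only if $n\ge5$ and $m\ge2$.
\end{corollary}

Like Rivi\`ere, we use the dipoles of Brezis--Coron--Lieb \cite{BCL}, that is, pairs of point singularities with opposite topological charges. The proof has three steps.
\begin{enumerate}
\item We construct a smooth bubble $\phi:\Sp^{2k}\to\Sp^2$ whose energy $c_*$ is the least among all noncontractible maps.
\item We show that a dipole of length $2\ell$ can be inserted into a smooth nonconstant solution at a cost of at most $2c_*\ell-c\ell^4$. In contrast, a dipole that disappears in a weak limit costs at least $2c_*\ell$.
\item We prescribe a dense and lacunary family of dipoles and minimize. If the weak limit were smooth on a ball, step (2) would contradict minimality.
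\end{enumerate}

For harmonic maps, strict inequalities as in step (2) go back to Brezis--Coron \cite{BC}, and their versions for dipoles to \cite{BBC,HLP,Riviere}. Rivi\`ere's argument also uses the explicit relaxed energy of \cite{BBC}, which comes from the sharp pointwise bound of the Jacobian by the Dirichlet density. There is no such tool here. For $k=2$ the charge lies in $\pi_4(\Sp^2)=\mathbb Z_2$ and is not given by any Jacobian, and the optimal bubble is not explicit.

Our argument avoids the relaxed energy. We compare maps only near a single dipole, by a surgery on a sphere around it, and a counting argument provides dipoles for which the surgery is possible. The energy gain in step (2) is read off from the conservation law and the leading term of $\phi$ at infinity. The origins of the other tools are indicated where they are used.

\section{Proof of the discontinuity theorem}

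Throughout this section $k\ge2$, $n=2k+1$, and $p\in\Sp^2$ is a fixed point. We use the following known results.
\begin{itemize}
\item[(K1)] A weakly $k$-polyharmonic map on a domain of dimension $2k$ is smooth. In higher dimensions it is smooth wherever it is H\"older continuous \cite{GS}.
\item[(K2)] $\pi_j(\Sp^2)\ne0$ for every $j\ge2$ \cite{IMW}. For $k=2$ we only need the classical case $j=4$.
\item[(K3)] Smooth solutions of analytic nonlinear elliptic systems are analytic \cite{Morrey}.
\end{itemize}

Put $e(u)=\sum_{i=1}^k|\na^iu|^{2k/i}$. For bounded maps, the Gagliardo--Nirenberg inequalities give
\begin{equation}\label{eq:GN}
\int_{B_1}e(u)\le C\int_{B_1}\big(|\na^ku|^2+|\na u|^2\big),
\end{equation}
with $C$ depending on $\|u\|_{L^\infty}$. For bounded $f,g$ and smooth $G$ we have $|\na^k(fg)|^2\le C(e(f)+e(g))$ and $|\na^k(G\circ f)|^2\le Ce(f)$. Hence products and smooth compositions preserve $H^k\cap L^\infty$, and they are continuous along uniformly bounded sequences that converge in $H^k$.

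\subsection{Construction of the least energy bubble}

The following lemma expresses the conservation law for sphere-valued maps, see \cite{CWY,Strzelecki}, in the form that we need.

\begin{lemma}[Rotation Lemma]\label{lem:rot}
Let $U$ be a bounded smooth domain of any dimension.
\begin{itemize}
\item[(a)] If $u_j\wto w$ in $H^k(U,\R^3)$ and $Q\in C^\infty(\overline U,SO(3))$, then
\[
E(Qu_j,U)-E(u_j,U)\to E(Qw,U)-E(w,U).
\]
\item[(b)] If $w\in H^k(U,\Sp^2)$ satisfies \eqref{eq:rot} on $U$, then it does so for all bounded, compactly supported $\xi\in H^k(U,\so(3))$. For such $\xi$,
\begin{equation}\label{eq:cons}
\int_U\na^kw\cdot\na^k(\xi w)=0,
\end{equation}
and $w$ is weakly $k$-polyharmonic.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\na^k(Qu)=Q\na^ku+Lu$, where $L$ has order at most $k-1$. Since $Q$ is orthogonal,
\[
E(Qu,U)-E(u,U)=\int_U\big(2Q\na^ku\cdot Lu+|Lu|^2\big).
\]
As $Lu_j\to Lw$ in $L^2$, this proves (a). The first claim in (b) follows by mollifying $\xi$. Differentiating $E(\exp(t\xi)w,U)$ at $t=0$ gives \eqref{eq:cons}. The choice $\xi=\varphi\otimes w-w\otimes\varphi$ then gives \eqref{eq:weak}.
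\end{proof}

On $\Sp^{2k}$, consider the operator $P=\prod_{i=0}^{k-1}\big(-\Delta_{\Sp^{2k}}+i(2k-1-i)\big)$ and put $E(u)=\int u\cdot Pu$. The operator $P$ is nonnegative and its kernel consists of the constants. By its conformal covariance (see \cite{Beckner}), $E$ is conformally invariant and equals $\int_{\R^{2k}}|\na^ku|^2$ in every stereographic chart. Lemma \ref{lem:rot}(a) also holds for this energy, because $Q^TPQ-P$ has order at most $2k-1$. By (K2), we may define
\[
c_*=\inf\big\{E(u):\ u\in C^0\cap H^k(\Sp^{2k},\Sp^2)\text{ is not null-homotopic}\big\}<\infty .
\]
We show that $c_*$ is attained, using the normalization of Hersch \cite{Hersch}. Minimizing sequences for such integrals were also studied by Gastel--Nerf \cite{GN}.

\begin{proposition}\label{prop:bubble}
There is a smooth map $\phi:\Sp^{2k}\to\Sp^2$, not null-homotopic, with $E(\phi)=c_*>0$.
\end{proposition}

\begin{proof}
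Let $u_j$ be a minimizing sequence. Let $\psi_a$, $a\in B_1^{2k+1}$, be the standard family of conformal diffeomorphisms of $\Sp^{2k}$, so that $\psi_a\to b$ a.e. as $a\to b\in\Sp^{2k}$. The mean value of $u_j\circ\psi_a$, as a function of $a$, is a continuous extension of $u_j$ to the closed ball. It must vanish somewhere, since otherwise its normalization would be a null-homotopy. We may therefore assume that each $u_j$ has mean value zero.

Along a subsequence, $u_j\wto\phi$ in $H^k$. The limit has mean value zero and $|\phi|=1$, so $0<E(\phi)\le c_*$. For smooth $\xi$, the map $\exp(\xi)u_j$ is homotopic to $u_j$. Lemma \ref{lem:rot}(a) then gives $E(\exp(\xi)\phi)\ge E(\phi)$. By Lemma \ref{lem:rot}(b) and (K1), applied in stereographic charts, $\phi$ is smooth.

Suppose that $\phi$ is null-homotopic. Then $\phi=Rp$ for a smooth null-homotopic map $R:\Sp^{2k}\to SO(3)$, and $R^Tu_j$ is homotopic to $u_j$. By Lemma \ref{lem:rot}(a),
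\[
c_*\le E(R^Tu_j)\to c_*-E(\phi),
\]
which is impossible. Thus $\phi$ is not null-homotopic and $E(\phi)=c_*$.
\end{proof}

Let $\gamma\in\pi_{2k}(\Sp^2)\setminus\{0\}$ be the class of $\phi$. We project stereographically from a point where $d\phi\ne0$, and we rotate the target so that $\phi$ takes the value $p$ there. Then $\phi:\R^{2k}\to\Sp^2$, and $\phi(z/|z|^2)$ is smooth at the origin. Hence there is a nonzero linear map $A:\R^{2k}\to T_p\Sp^2$ such that, for all $i\ge0$,
\begin{equation}\label{eq:tail}
\begin{aligned}
|\na^i(\phi-p)|&\le C_i(1+|z|)^{-1-i}&&\text{on }\R^{2k},\\
\big|\na^i\big(\phi-p-Az/|z|^2\big)\big|&\le C_i|z|^{-2-i}&&\text{for }|z|\ge1.
\end{aligned}
\end{equation}
By a \emph{rotated copy} of $\phi$ we mean a map $O_1\phi(O_2\,\cdot)$, where $O_1\in SO(3)$ fixes $p$ and $O_2\in SO(2k)$. It has the same energy and the same class, and it satisfies \eqref{eq:tail} with $O_1AO_2$ in place of $A$.

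For a linear map $\xi:\R^{2k}\to\so(3)$, put
\[
I(\xi,\phi)=\int_{\R^{2k}}\na^k\phi\cdot\na^k\big(\xi(z)(\phi-p)\big)\,dz .
\]
By \eqref{eq:tail}, the integrand is $O((1+|z|)^{-2k-1})$.

\begin{lemma}\label{lem:pairing}
There is $c_1>0$ with the following property. For every linear $\xi$, some rotated copy $\phi'$ of $\phi$ satisfies $I(\xi,\phi')\le-c_1|M|$, where $M:\R^{2k}\to T_p\Sp^2$ is given by $Mz=\xi(z)p$.
\end{lemma}

\begin{proof}
Let $\zeta\in C_0^\infty(B_2)$ equal $1$ on $B_1$, and put $\zeta_\rho=\zeta(\cdot/\rho)$. By \eqref{eq:cons},
\[
0=\int\na^k\phi\cdot\na^k\big(\zeta_\rho\,\xi(z)(\phi-p)\big)+\int\na^k\phi\cdot\na^k(\zeta_\rho Mz).
\]
As $\rho\to\infty$, the first term tends to $I(\xi,\phi)$ by dominated convergence. Since $k\ge2$, the tensor $\na^k(\zeta_\rho Mz)$ is supported in $\{\rho\le|z|\le2\rho\}$ and has size $O(\rho^{1-k})$. By \eqref{eq:tail} and scaling, the second term tends to
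\[
\int\na^k\big(Az/|z|^2\big)\cdot\na^k(\zeta Mz)=(-1)^k\int(A\na\log|z|)\cdot\Delta^k(\zeta Mz).
\]
In $\R^{2k}$ we have $\Delta^k\log|z|=b_k\de_0$ with $b_k\ne0$. Therefore
\[
I(\xi,\phi)=(-1)^kb_k\operatorname{tr}(A^TM).
\]

Suppose that $\operatorname{tr}((O_1AO_2)^TM)=0$ for all $O_1,O_2$ as above. Since $SO(2k)$ spans the space of all $2k\times2k$ matrices, the ranges of $O_1A$ and $M$ are orthogonal for every $O_1$. As $A\ne0$, this forces $M=0$. Hence $\max_{O_1,O_2}|\operatorname{tr}((O_1AO_2)^TM)|$ is a norm of $M$. Replacing $O_2$ by $-O_2\in SO(2k)$ reverses the sign of the trace, and the lemma follows.
\end{proof}

\subsection{Insertion of dipoles}

Fix $\Om$ and $u_0$ as in Theorem \ref{thm:main}. If a map $u$ into $\Sp^2$ is continuous outside a finite set, its \emph{charge} at a point $a$ is the class in $\pi_{2k}(\Sp^2)$ of its restriction to a small sphere around $a$. A \emph{dipole} is an oriented closed segment $[a^-,a^+]\subset\Om$.

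For a finite family $\DD$ of dipoles, let $\CC(\DD)$ be the set of maps $u\in H^k(\Om,\Sp^2)$ with the following properties:
\begin{itemize}
\item $u-u_0\in H_0^k(\Om)$, and $u$ is continuous in $\Om$ outside some finite set;
\item the charge of $u$ at each point $a\in\Om$ is $(n^+(a)-n^-(a))\gamma$, where $n^\pm(a)$ is the number of dipoles in $\DD$ with $a^\pm=a$.
\end{itemize}
Thus finitely many further discontinuities of charge zero are allowed. Put
\[
m(\DD)=\inf\{E(u,\Om):u\in\CC(\DD)\}.
\]
The set $\CC(\DD)$ is invariant under $u\mapsto\exp(\xi)u$ for $\xi\in C_0^\infty(\Om,\so(3))$.

Near a dipole with end points $a^\pm=x_0\pm\ell\nu$, where $|\nu|=1$, we write $x=x_0+t\nu+z$ with $z\in\nu^\perp\cong\R^{2k}$. For $|t|<\ell$ we set $d(t)=(\ell^2-t^2)/(2\ell)$. Then
\begin{equation}\label{eq:d}
0<d\le\ell-|t|,\qquad|\pa_t^a\log d|\le C_ad^{-a}\quad(a\ge1).
\end{equation}
Suppose that a map is continuous except at $a^\pm$ and constant outside the spindle $\{|t|<\ell,\ |z|\le d(t)\}$. Then its two charges are opposite. We orient $\nu^\perp$ so that the charge at $a^+$ is the class of the slices $\{t=\mathrm{const}\}$, $|t|<\ell$.

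\begin{lemma}\label{lem:thin}
There is a constant $C_0$ with the following property. Let $\DD'$ be obtained from $\DD$ by adding or deleting dipoles of total length $L$. For every $u\in\CC(\DD)$ and $\kappa>0$ there is $u'\in\CC(\DD')$ with
\[
E(u',\Om)\le E(u,\Om)+C_0L+\kappa,\qquad\|u'-u\|_{L^2}\le\kappa .
\]
In particular, $\CC(\DD)\neq\emptyset$ and $|m(\DD')-m(\DD)|\le C_0L$.
\end{lemma}

\begin{proof}
It suffices to treat one dipole. The fibration $SO(3)\to\Sp^2$, $Q\mapsto Qp$, has fibre $\Sp^1$. Since $2k\ge4$, every map $\Sp^{2k}\to\Sp^2$ lifts. Choose a smooth map $q:\R^{2k}\to SO(3)$, equal to the identity outside $B_1$, such that $qp$ has class $\gamma$ if the dipole is added and $-\gamma$ if it is deleted.

For small $\rho>0$, let $Q(x)=q\big(z/(\rho d(t))\big)$ for $|t|<\ell$, and let $Q$ be the identity elsewhere. By \eqref{eq:d}, $|\na^iQ|\le C(\rho d)^{-i}$ on the set $V=\{|t|<\ell,\ |z|\le\rho d\}$, and $Q$ is the identity off $V$. Hence $Q\in H^k$ and $\int e(Q)\le C\ell$. The map $u'=Qu$ satisfies
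\[
E(u',\Om)\le E(u,\Om)+C\ell+C\int_Ve(u),
\]
and $|V|\to0$ as $\rho\to0$.

On a small sphere around $a^\pm$, write $u=Wp$ with $W$ continuous and $SO(3)$-valued. The pointwise product induces the addition in $\pi_{2k}(SO(3))$. Thus the charge of $u'$ is the sum of the charges of $Qp$ and $u$, and $u'\in\CC(\DD')$. The last assertions follow, because $u_0\in\CC(\emptyset)$.
\end{proof}

Now we prove the key estimate.

\begin{proposition}\label{prop:key}
Let $U\subset\R^n$ be a ball and let $w\in C^\infty(\overline U,\Sp^2)$ be $k$-polyharmonic. Let $\nu$ be a unit vector such that the restriction of $dw$ to $\nu^\perp$ vanishes nowhere on $\overline U$. Then there are $c,\ell_0>0$ with the following property. If $\ell\le\ell_0$ and $\overline B_\ell(x_0)\subset U$, there is $v\in H^k(U,\Sp^2)$ which equals $w$ outside $\overline B_\ell(x_0)$, is smooth except at the points $x_0\pm\ell\nu$, has charges $\pm\gamma$ there, and satisfies
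\[
E(v,U)\le E(w,U)+2c_*\ell-c\,\ell^4 .
\]
\end{proposition}

\begin{proof}
Fix $R\in C^\infty(\overline U,SO(3))$ with $Rp=w$. All constants below may depend on $R$ and $w$, but not on $x_0$ or $\ell$. Put
\[
\xi(z)=R(x_0)^T\,dR(x_0)z\in\so(3),\qquad z\in\nu^\perp .
\]
Then $\xi(z)p=R(x_0)^Tdw(x_0)z$. By Lemma \ref{lem:pairing}, after replacing $\phi$ by a rotated copy we have $I(\xi,\phi)\le-c_2$, where $c_2>0$ does not depend on $x_0$.

Let $\la(t)=\ell\,d(t)^2$, so that $\la/d\le\ell^2$. Let $\chi\in C_0^\infty(B_1^{2k})$ equal $1$ on $B_{1/2}$. Define
\[
\Phi=\frac{p+\chi(z/d)\big(\phi(z/\la)-p\big)}{\big|p+\chi(z/d)\big(\phi(z/\la)-p\big)\big|}\quad\text{for }|t|<\ell,
\]
and $\Phi=p$ elsewhere. This is well defined for small $\ell$, since $|\phi(z/\la)-p|\le C\ell^2$ when $|z|\ge d/2$. Put
\[
\Psi=\Phi-p,\qquad v=R\Phi=w+R\Psi .
\]
The map $v$ has the required singular points and charges.

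Write $\sigma=\la+|z|$. The function $\Psi$ is supported in the spindle, where $\sigma\le2d\le2\ell$. There \eqref{eq:tail} and \eqref{eq:d} give
\begin{equation}\label{eq:symbol}
|\pa_t^a\na_z^b\Psi|\le C\,d^{-a}\la\,\sigma^{-1-b}.
\end{equation}
In particular $\Psi\in H^k(\R^n)$. Put $\omega=(\la/d)^2\log(d/\la)$. Then $\omega\le C\ell^4|\log\ell|$, and
\begin{equation}\label{eq:ints}
\int_{|z|<d}\frac{\la^2}{d^2\sigma^{2k}}\,dz\le C\omega,\qquad\int_{|z|<d}\frac{\la^2}{\sigma^{2k+1}}\,dz\le C\la .
\end{equation}
We estimate the two terms in
\[
E(v,U)-E(w,U)=2(-1)^k\int\Delta^kw\cdot R\Psi+\int|\na^k(R\Psi)|^2 .
\]

The equation says that $\Delta^kw$ is parallel to $w$, and $w\cdot R\Psi=p\cdot\Psi=-\frac12|\Psi|^2$. On each slice, the first term is therefore bounded by $C\int|\Psi|^2dz\le C\omega$.

By \eqref{eq:symbol}, the components of $\na^k(R\Psi)$ that contain a $t$-derivative are $O(d^{-1}\la\sigma^{-k})$. They contribute at most $C\omega$ on each slice. For the remaining components, we use that $R^T\na_zR=\na_z\xi+O(\ell)$ on the spindle. Leibniz's rule gives
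\[
R^T\na_z^k(R\Psi)=\na_z^k\Psi+\Xi+O(\ell\la\sigma^{-k}),
\]
where $\Xi=\na_z^k(\xi\Psi)-\xi\na_z^k\Psi=O(\la\sigma^{-k})$. As $\xi$ is skew-symmetric, it follows that
\[
|\na^k_z(R\Psi)|^2=|\na_z^k\Psi|^2+2\na_z^k\Psi\cdot\na_z^k(\xi\Psi)+O\big(\ell\la^2\sigma^{-2k-1}+\la^2\sigma^{-2k}\big).
\]
We have $\Psi=\phi(z/\la)-p$ for $|z|\le d/2$. Hence, by scaling, \eqref{eq:tail} and \eqref{eq:symbol},
\begin{gather*}
\int|\na_z^k\Psi|^2dz\le c_*+C\frac{\la^2}{d^2},\\
\int\na_z^k\Psi\cdot\na_z^k(\xi\Psi)\,dz=\la I(\xi,\phi)+O\Big(\frac{\la^2}{d}\Big).
\end{gather*}
Collecting these estimates and using \eqref{eq:ints}, we obtain
\[
E(v,U)-E(w,U)\le\int_{-\ell}^{\ell}\big(c_*-2c_2\la+C\ell\la+C\omega\big)\,dt .
\]
Since $\int_{-\ell}^\ell\la\,dt=\frac4{15}\ell^4$, the right-hand side is at most
\[
2c_*\ell-\tfrac8{15}c_2\ell^4+C\ell^5|\log\ell| .
\]
This proves the proposition.
\end{proof}

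\subsection{Surgery on a sphere}

We use mollification with a variable radius, a device of Schoen--Uhlenbeck \cite{SU}. For higher order Sobolev spaces see Bousquet--Ponce--Van Schaftingen \cite{BPV}.

Fix $\eta\in C_0^\infty(B_1)$ with $\int\eta=1$ and with vanishing moments of orders $1,\dots,k$. Fix a smooth function $\beta$ on $[0,\infty)$ with $0\le\beta'\le\frac14$, which equals $\tau/4$ for $\tau\le\frac12$ and is constant for $\tau\ge1$. For $s\in[\frac35,\frac45]$ and $0<\de<\frac1{100}$, put
\[
A_t=\big\{x:\big||x|-s\big|<t\big\},\qquad\psi(x)=\de\,\beta\big(\big||x|-s\big|/\de\big).
\]
For $f$ defined on $B_1$, let
\[
Tf(x)=\int f(x+\psi(x)y)\,\eta(y)\,dy,\qquad x\in B_{9/10}.
\]
This operator has the following properties. The constants $C$ do not depend on $s$ or $\de$, and the constants $C_\de$ do not depend on $s$.

\smallskip
\noindent(T1) For $0\le i\le k$ and $q\ge1$,
\[
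\|\na^iTf\|_{L^q(A_{2\de}\setminus\pa B_s)}\le C\|\na^if\|_{L^q(A_{3\de})}+C_\de\sum_{1\le a<i}\|\na^af\|_{L^q(B_1)}.
\]
This follows from the chain rule. Indeed, the maps $x\mapsto x+\psi(x)y$ are uniformly bi-Lipschitz and move points by at most $\de/4$, and $|\na^a\psi|\le C\de^{1-a}$ off $\pa B_s$.

\smallskip
\noindent(T2) Outside $A_\de$, the operator $T$ is a convolution at a scale comparable to $\de$. There, $|\na^iTf|\le C_\de\|f\|_{L^1(B_1)}$ for $0\le i\le k$, and $|\na^iTf|\le C_\de\|\na f\|_{L^1(B_1)}$ for $1\le i\le k$.

\smallskip
\noindent(T3) The function $Tf$ is smooth off $\pa B_s$. It is continuous on $\pa B_s$ if $f$ is continuous near $\pa B_s$. If $f\in H^k(B_1)$, then the function equal to $f$ on one side of $\pa B_s$ and to $Tf$ on the other side belongs to $H^k(B_{9/10})$. Indeed, for smooth $f$ the moment conditions give $Tf-f=O(\psi^{k+1})$, so the derivatives match on $\pa B_s$. The general case follows by density, using (T1) and (T2).

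\smallskip
Given $u\in H^k(B_1,\Sp^2)$, we call $s$ \emph{good} for $u$ if
\begin{equation}\label{eq:good}
\int_{A_t\cap B_1}e(u)\le100\,t\int_{B_1}e(u)\qquad\text{for all }t>0 .
\end{equation}
By the one-dimensional maximal inequality, the good radii in $[\frac35,\frac45]$ form a set of measure greater than $\frac1{10}$.

\smallskip
\noindent(T4) If $s$ is good for $u$, then
\begin{align*}
\big||Tu|-1\big|^{2k}&\le C\int_{B_1}e(u)&&\text{on }A_{2\de},\\
\big||Tu|-1\big|^{2k}&\le C_\de\int_{B_1}e(u)&&\text{on }B_{9/10}.
\end{align*}
Indeed, since $|u|=1$ and $n=2k+1$, Poincar\'e's inequality gives
\[
\big||Tu(x)|-1\big|^{2k}\le\frac{C}{\psi(x)}\int_{B_{\psi(x)}(x)}|\na u|^{2k}.
\]
If $x\in A_{2\de}$, then $B_{\psi(x)}(x)\subset A_{17\psi(x)}$ and \eqref{eq:good} applies. Otherwise $\psi(x)\ge\de/8$.

\begin{lemma}[Surgery Lemma]\label{lem:surgery}
There is $\ep_0>0$ with the following property. Suppose that $u_j\wto w$ in $H^k(B_1,\Sp^2)$, that $w\in C^\infty(\overline B_1)$, and that $\int_{B_1}e(u_j)\le\ep_0$. Let $s_j$ be good for $u_j$, and suppose that $u_j$ is continuous near $\pa B_{s_j}$. Then for every $\kappa>0$ and all large $j$ there are $u_j^-,u_j^+\in H^k(B_1,\Sp^2)$, both continuous near $\pa B_{s_j}$, such that:
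\begin{itemize}
\item[(a)] $u_j^-$ equals $u_j$ in $B_{s_j}$, is continuous outside $B_{s_j}$, and equals $w$ outside $B_{9/10}$;
\item[(b)] $u_j^+$ equals $u_j$ outside $B_{s_j}$, is continuous in $B_{s_j}$, and equals $w$ in $B_{1/2}$;
\item[(c)] $u_j^\pm\wto w$ in $H^k(B_1)$, and
\[
E(u_j^-,B_1)+E(u_j^+,B_1)\le E(u_j,B_1)+E(w,B_1)+\kappa .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take $s=s_j$ and a small $\de$. Let $\zeta$ be a cutoff function supported in $A_{2\de}$ and equal to $1$ on $A_\de$, with derivatives bounded by $C_\de$. Put
\[
f_j=w+\zeta\,T(u_j-w).
\]
Outside $A_\de$, (T2) shows that $f_j-w\to0$ in $C^k$. On $A_\de$ we have $f_j=Tu_j+(w-Tw)$, so (T4) gives
\[
\big||f_j|-1\big|\le C\ep_0^{1/2k}+C(w)\de .
\]
Hence $|f_j|\ge\frac12$ if $\ep_0$ and $\de$ are small and $j$ is large.

For $1\le a<i\le k$, the sequence $\na^a(u_j-w)$ is bounded in $L^{2k/a}$ and tends to zero in $L^2$. It therefore tends to zero in $L^{2k/i}$. By (T1) and \eqref{eq:good},
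\begin{equation}\label{eq:shell}
\limsup_{j\to\infty}\int_{A_{2\de}}e(f_j)\le C(w)\de .
\end{equation}

Let $u_j^-$ equal $u_j$ in $B_{s_j}$ and $f_j/|f_j|$ outside. Let $u_j^+$ equal $f_j/|f_j|$ in $B_{s_j}$ and $u_j$ outside. By (T3), these maps lie in $H^k$ and satisfy (a) and (b). They are bounded in $H^k$ and tend to $w$ in $L^2$. Outside $A_{2\de}$, one of them equals $u_j$ and the other equals $w$. Inside $A_{2\de}$, one of them equals $u_j$ and the other equals $f_j/|f_j|$. Thus \eqref{eq:shell} gives (c) when $\de$ is small.
\end{proof}

\subsection{Partial regularity in the presence of finitely many dipoles}

Proposition \ref{prop:key} gives no gain when $w$ is constant. To exclude this case we use unique continuation, which requires partial regularity. The same argument will show that small oscillation produces regular points. It follows the hybrid inequality method of Hardt--Kinderlehrer--Lin \cite{HKL}.

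\begin{lemma}\label{lem:reg}
There is $\eta_0>0$, depending only on $k$, with the following property. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $w$ is the weak limit of a minimizing sequence $u_j$ in $\CC(\DD)$, and $U$ is the complement in $\Om$ of the dipoles of $\DD$;
\item[(b)] $w\in H^k(\Om,\Sp^2)$ satisfies \eqref{eq:rot}, and $U\subset\Om$ is a ball with $\osc_Uw\le\eta_0$.
\end{itemize}
Then $w$ is smooth in $U$ outside a relatively closed set of finite $\HH^1$-measure.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:rot}, $w$ is weakly $k$-polyharmonic in both cases. In case (b), put $u_j=w$. Along a subsequence, $|\na^ku_j|^2dx\wto\mu\ge|\na^kw|^2dx$. For $\overline B_r(x)\subset U$, set
\[
\theta(x,r)=r^{-1}\mu(\overline B_r(x))+r^{2-n}\int_{B_r(x)}|\na w|^2 .
\]

\smallskip
\noindent\emph{Step 1. There is $\ep_1>0$ such that $\theta(x,r)\le\ep_1$ implies}
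\begin{equation}\label{eq:hybrid}
\theta(x,r/2)\le\tfrac14\theta(x,r)+Cr^{2-n}\int_{B_r(x)}|\na w|^2 .
\end{equation}
Rescale $B_r(x)$ to $B_1$. By \eqref{eq:GN}, $\limsup_j\int_{B_1}e(u_j)\le C\theta(0,1)$. Choose a radius $s=s_j$ that is good for $u_j$. In case (a), choose it so that $u_j$ is also continuous near $\pa B_s$. If $\ep_1$ is small in terms of $\de$, then (T4) gives $|Tu_j|\ge\frac12$ for large $j$. Let $\tilde u_j$ equal $Tu_j/|Tu_j|$ in $B_s$ and $u_j$ elsewhere.

In case (a), all charges of $u_j$ in $B_1$ vanish, so $\tilde u_j\in\CC(\DD)$. In case (b), $|\tilde u_j-w|\le C\eta_0$. For small $\eta_0$ we can then write $\tilde u_j=\exp(\xi)w$, where $\xi$ is a smooth function of $(w,\tilde u_j)$ that vanishes on the diagonal, and Lemma \ref{lem:rot}(b) applies. In both cases,
\[
E(u_j,B_s)\le E(\tilde u_j,B_s)+o(1)\le C\int_{B_s}e(Tu_j)+o(1).
\]
Since $\|\na u_j\|_{L^2(B_1)}\le1$ for large $j$, (T1), (T2) and \eqref{eq:good} give
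\[
\int_{B_s}e(Tu_j)\le C\de\int_{B_1}e(u_j)+C_\de\sum_{1\le a<i\le k}\int_{B_1}|\na^au_j|^{2k/i}+C_\de\int_{B_1}|\na u_j|^2 .
\]
In the middle term, $2\le2k/i<2k/a$ and $a<k$. By Young's inequality and interpolation, this term is at most $\de\int_{B_1}e(u_j)+C'_\de\int_{B_1}|\na u_j|^2$. Letting $j\to\infty$, we obtain
\[
\mu(\overline B_{1/2})\le C\de\,\theta(0,1)+C''_\de\int_{B_1}|\na w|^2 .
\]
We fix $\de$ small and then $\ep_1$, and \eqref{eq:hybrid} follows.

\smallskip
\noindent\emph{Step 2. For every $\kappa>0$, if $\theta(x,r)$ is small enough, then}
\begin{equation}\label{eq:lin}
(\rho r)^{2-n}\int_{B_{\rho r}(x)}|\na w|^2\le\big(C\rho^2+\kappa\rho^{2-n}\big)\theta(x,r)\qquad(0<\rho\le1).
\end{equation}
Rescale to $B_1$ and write $\theta=\theta(0,1)$. Expand $\na^kw\cdot\na^k((\varphi\cdot w)w)$ by Leibniz's rule. Since $|w|=1$, the product $\na^kw\cdot w$ is quadratic in the lower derivatives of $w$. Thus every term contains at least two differentiated factors, of total order at most $2k$. By Young's inequality, each term is bounded by
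\[
C\|\varphi\|_{C^k}\Big(e(w)+\sum_{i=1}^k|\na^iw|^2\Big).
\]
Hence \eqref{eq:weak} and \eqref{eq:GN} give
\[
\Big|\int_{B_1}\na^kw\cdot\na^k\varphi\Big|\le C\theta\|\varphi\|_{C^k}\qquad\text{for }\varphi\in C_0^\infty(B_1,\R^3).
\]
Let $\bar w$ be the mean value of $w$. The map $(w-\bar w)/\sqrt\theta$ is bounded in $H^k(B_1)$, and every weak limit of such maps as $\theta\to0$ solves $\Delta^kh=0$. By Rellich's theorem, for small $\theta$ there is $h$ with
\[
\Delta^kh=0,\qquad\|h\|_{H^k}^2\le C\theta,\qquad\int_{B_1}|\na(w-h)|^2\le\frac{\kappa\theta}2 .
\]
Interior estimates for $h$ now give \eqref{eq:lin}.

\smallskip
\noindent\emph{Step 3. Conclusion.} Put $\theta_i=\theta(x,2^{-i}r)$, so that $\theta_i\le2^{in}\theta_0$. Given $J$ and $\kappa$, if $\theta_0$ is small enough, then \eqref{eq:hybrid} and \eqref{eq:lin} give
\[
\theta_{i+1}\le\tfrac14\theta_i+C\big(4^{-i}+\kappa2^{in}\big)\theta_0\qquad(0\le i<J).
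\]
Hence $\theta_J\le C(J4^{-J}+\kappa2^{Jn})\theta_0$. We choose $J$ and then $\kappa$ so that $\theta_J\le\theta_0/2$.

We iterate this at every point of $B_{r/2}(x)$ and apply Morrey's lemma. This gives $\ep_2>0$ such that $w$ is H\"older continuous in $B_{r/2}(x)$ whenever $\theta(x,r)\le\ep_2$. By (K1), it is then smooth there.

At a singular point $x\in U$ we therefore have $\theta(x,r)>\ep_2$ for all small $r$. By H\"older's inequality, the finite measure $\mu+|\na w|^{2k}dx$ gives mass at least $cr$ to $\overline B_r(x)$. A covering argument finishes the proof.
\end{proof}

\begin{lemma}\label{lem:nonconst}
For every finite family $\DD$ and every ball $V\subset\Om$ there is $\de(\DD,V)>0$ with the following property. If $u\in\CC(\DD)$ and $E(u,\Om)\le m(\DD)+\de(\DD,V)$, then
\[
\inf_{b\in\R^3}\int_V|u-b|^2\ge\de(\DD,V).
\]
\end{lemma}

\begin{proof}
Otherwise some minimizing sequence in $\CC(\DD)$ has a weak limit $w$ that is constant on $V$. By Lemma \ref{lem:reg}(a), $w$ is smooth outside a relatively closed subset of $\Om$ of finite $\HH^1$-measure. The complement of this set is connected, because $n\ge5$.

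On this complement, $\Delta^kw=(w\cdot\Delta^kw)w$. Since $|w|=1$, the factor $w\cdot\Delta^kw$ is a polynomial in derivatives of $w$ of order less than $2k$. By (K3), $w$ is analytic there, and hence constant. This is impossible, since $w$ has the trace of $u_0$.
\end{proof}

\subsection{Minimization with a dense family of dipoles}

We are now in a position to prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1. Choice of the dipoles.} Let $V_1,V_2,\dots$ be balls that form a basis of the topology of $\Om$. For $g\ge1$, let $r_g=1/g!$, and let $X_g$ be the set of points $x\in4r_g\mathbb Z^n$ with $\overline B_{2r_g}(x)\subset\Om$. Let $\nu_g$ be the first coordinate vector if $g$ is odd, and the second if $g$ is even. The dipoles of generation $g$ are the segments
\[
[x-\ell_g\nu_g,\ x+\ell_g\nu_g],\qquad x\in X_g,
\]
where $0<\ell_g<r_g/4$ is to be chosen.

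Let $\DD_g$ consist of the generations $1,\dots,g$, with $\DD_0=\emptyset$. Let $\tau_g$ be the total length of all the generations after the $g$-th. The number $\de_g=\de(\DD_g,V_g)$ depends only on $\ell_1,\dots,\ell_g$. We can therefore choose the $\ell_g$ one after another so that
\begin{equation}\label{eq:lacunary}
C_0\tau_0\le\ep,\qquad\tau_g\le\min\Big\{\ell_g^5,\ \frac{\de_g}{4C_0}\Big\}\quad\text{for all }g\ge1 .
\end{equation}

Choose $u_j\in\CC(\DD_j)$ with
\begin{equation}\label{eq:almostmin}
E(u_j,\Om)\le m(\DD_j)+1/j .
\end{equation}
By Lemma \ref{lem:thin}, $m(\DD_j)\le E(u_0,\Om)+\ep$. Along a subsequence, $u_j\wto w$ in $H^k(\Om)$, and $e(u_j)\,dx\wto\mu$ for a finite measure $\mu$. The map $w$ has the boundary data of $u_0$ and satisfies (ii). By \eqref{eq:almostmin} and Lemma \ref{lem:rot}, it satisfies (iii) and is weakly $k$-polyharmonic.

\smallskip
\noindent\emph{Step 2. The map $w$ is not constant on any ball.} Fix $g$. For $j>g$, we delete the dipoles of $\DD_j\setminus\DD_g$ by Lemma \ref{lem:thin}. This gives $u_j'\in\CC(\DD_g)$ with $\|u_j'-u_j\|_{L^2}\le1/j$ and
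\begin{equation}\label{eq:delete}
E(u_j',\Om)\le m(\DD_g)+2C_0\tau_g+2/j .
\end{equation}
If $g\ge1$ and $j$ is large, the right-hand side is at most $m(\DD_g)+\de_g$. Lemma \ref{lem:nonconst} then shows that $w$ is not constant on $V_g$.

\smallskip
\noindent\emph{Step 3. The map $w$ is not smooth on any ball.} Suppose the contrary. By Step 2 there is a ball $U\Subset\Om$ such that $w\in C^\infty(\overline U)$ and, for $\nu=\nu_1$ or $\nu=\nu_2$, the restriction of $dw$ to $\nu^\perp$ vanishes nowhere on $\overline U$. Let $c$ and $\ell_0$ be given by Proposition \ref{prop:key}, and fix $R\in C^\infty(\overline U,SO(3))$ with $Rp=w$.

Let $g$ be large with $\nu_g=\nu$, and write $r=r_g$ and $\ell=\ell_g$. The balls $\overline B_r(x)$, $x\in X_g$, are disjoint, and at least $c(U)r^{-n}$ of them lie in $U$. At most $C/r$ of them satisfy $\mu(\overline B_r(x))\ge\ep_0r$. A segment of length $L$ meets at most $C(1+L/r)$ of them, so at most $C(r_{g-1}^{-n}+r^{-1})$ of them meet a dipole of $\DD_{g-1}$. Both exceptional numbers are $o(r^{-n})$ as $g\to\infty$.

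We can thus fix $x_0\in X_g$ such that $B=B_r(x_0)$ has the following properties:
\begin{itemize}
\item $\overline B\subset U$ and $\mu(\overline B)<\ep_0r$;
\item the only dipole of $\DD_g$ that meets $\overline B$ is $[x_0-\ell\nu,x_0+\ell\nu]$.
\end{itemize}

After rescaling $B$ to $B_1$, the radii of the spheres that meet a dipole of a later generation form a set of measure at most $\tau_g/r<\frac1{20}$. Hence, for large $j$, there is a good radius $s_j$ for the rescaled $u_j$ such that the boundary of $B_j'=B_{s_jr}(x_0)$ meets no dipole and no discontinuity of $u_j$. We apply Lemma \ref{lem:surgery} and scale back. This gives maps $u_j^\pm$ on $B$ with
\begin{equation}\label{eq:sum}
E(u_j^-,B)+E(u_j^+,B)\le E(u_j,B)+E(w,B)+\ell^5 .
\end{equation}

We first bound the energy of $u_j^-$ from below. The map $\Phi_j=R^Tu_j^-$ equals $p$ near $\pa B$, and we extend it by $p$ to $\R^n$. Its charges are those prescribed by the dipoles of $\DD_j$ that lie in $B_j'$. Consider a hyperplane
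\[
\{x:(x-x_0)\cdot\nu=t\},\qquad|t|<\ell,
\]
which meets no dipole of a later generation and no discontinuity of $\Phi_j$. These values of $t$ form a set of measure at least $2\ell-\tau_g$. The charges on one side of such a hyperplane add up to $\pm\gamma\ne0$. The restriction of $\Phi_j$ to it is therefore not null-homotopic, and for almost every such $t$ it has energy at least $c_*$. By Lemma \ref{lem:rot}(a) with $Q=R^T$,
\[
E(u_j^-,B)-E(w,B)=E(\Phi_j,B)+o(1)\ge c_*(2\ell-\tau_g)+o(1).
\]
Together with \eqref{eq:sum} and \eqref{eq:lacunary}, this gives
\begin{equation}\label{eq:saving}
E(u_j^+,B)\le E(u_j,B)-2c_*\ell+(c_*+1)\ell^5+o(1).
\end{equation}

Now extend $u_j^+$ by $u_j$ to $\Om$. It belongs to the class obtained from $\DD_j$ by deleting the dipoles that lie in $B_j'$, and it equals $w$ on $B_{r/2}(x_0)$. We restore the central dipole by Proposition \ref{prop:key}, at a cost of at most $2c_*\ell-c\ell^4$. We then restore the other deleted dipoles by Lemma \ref{lem:thin}, at a cost of at most $(C_0+1)\ell^5$. The resulting map lies in $\CC(\DD_j)$. By \eqref{eq:saving} and \eqref{eq:almostmin},
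\[
m(\DD_j)\le m(\DD_j)-c\ell^4+(c_*+C_0+2)\ell^5+o(1).
\]
Letting $j\to\infty$, we find $c\le(c_*+C_0+2)\ell_g$. Since $c$ does not depend on $g$, this is false for large $g$.

\smallskip
\noindent\emph{Step 4. Conclusion.} If $\osc_Bw\le\eta_0$ for some ball $B\subset\Om$, then Lemma \ref{lem:reg}(b) makes $w$ smooth on a smaller ball. This contradicts Step 3, and (i) follows.

Finally, repeat the construction for a sequence of values of $\ep$ decreasing to zero. If it produced only finitely many maps, one map $w$ would occur for arbitrarily small $\ep$. By \eqref{eq:delete} with $g=0$ and a diagonal argument, $w$ would be the weak limit of a minimizing sequence in $\CC(\emptyset)$. By Lemma \ref{lem:reg}(a) it would be smooth on some ball, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Apply Theorem \ref{thm:main} on $B_1^{2k+1}$, with $\ep$ small and with $u_0$ close to a constant in $C^k$. Extend $w$ to $B_1^n$ independently of the last $n-2k-1$ variables, and regard $\Sp^2$ as a great sphere in $\Sp^m$. Then \eqref{eq:weak} persists, by Fubini's theorem and because only the first three components of $\varphi$ contribute.

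It remains to prove the converse for $k=2$. If $n\le3$, maps in $H^2$ are continuous. If $n=4$, (K1) applies. If $m=1$, every $u\in H^2(B_1^n,\Sp^1)$ has the form $u=\exp(i\vartheta)$ with $\vartheta\in H^2\cap W^{1,4}$, and
\[
|\na^2u|^2=|\na^2\vartheta|^2+|\na\vartheta|^4 .
\]
The energy is convex in $\vartheta$. Every weak solution is therefore minimizing, hence stationary, and it is partially regular by \cite{CWY}.
\end{proof}

\subsection{A concluding remark on other targets}

For a closed submanifold $N\subset\R^L$, a map $u\in H^k(\Om,N)$ is weakly $k$-polyharmonic if
\[
\int_\Om\na^ku\cdot\na^k\big(P_N(u)\varphi\big)=0\qquad\text{for all }\varphi\in C_0^\infty(\Om,\R^L),
\]
where $P_N(y)$ is the orthogonal projection onto $T_yN$. Suppose that $N$ contains a round two-sphere $a+\rho\Sp^2$, lying in an affine three-space $a+W$, such that $y-a$ is normal to $N$ at each point $y$ of this sphere. Let $w$ be given by Theorem \ref{thm:main} and put $u=a+\rho w$.

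Only the $W$-component $\psi$ of $P_N(u)\varphi$ contributes to the integral above. It is orthogonal to $w$, so $\psi=\xi w$ with $\xi=\psi\otimes w-w\otimes\psi$. By \eqref{eq:cons}, the integral vanishes. Thus the first assertion of Corollary \ref{cor:main} holds for $N$.

This applies to the groups $SO(m)$ with $m\ge4$, which are among the targets discussed in \cite{GWX}. Take the block matrices $y=\operatorname{diag}(L_q,I_{m-4})$, where $L_q$ is left multiplication by a unit imaginary quaternion $q$, and let $a=\operatorname{diag}(0,I_{m-4})$. Then $y^T(y-a)=\operatorname{diag}(I_4,0)$ is symmetric, so $y-a$ is normal to $SO(m)$ at $y$.

\end{document}
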